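\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}_n}
\newcommand{\Loc}{\mathcal{L}oc_n}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\gr}{\on{gr}}
\newcommand{\Dfl}{D^{\mathrm{fl}}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

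\title[Geometric Langlands for all flat connections]{Geometric Langlands correspondence in positive characteristic for all flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the geometric Langlands functor for $GL_n$ in characteristic $p$ to the whole moduli stack $\Loc$ of flat connections on a curve of genus $g\geq 2$, where $(n,g)\neq(2,2)$. No condition is put on the spectral curve, and no stability condition is imposed. For $p>n$, the kernel of Bezrukavnikov--Braverman extends to a Cohen--Macaulay family of Hecke eigensheaves over $\Loc$. For $p>2n^3g$, the resulting functor is fully faithful on the category generated by direct images of flat sheaves on smooth affine charts of $\Loc$. Its image is generated by localizations of explicit induced $\cD$-modules. We also prove that, in characteristic zero, the Fourier--Mukai transform of the Hitchin system is fully faithful on the perfect complexes on every quasi-compact open substack of the stack of all Higgs bundles.
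\end{abstract}

\maketitle

\section{Introduction}

\subsection{Geometric Langlands in positive characteristic}
Let $X$ be a smooth projective curve over an algebraically closed field $k$. The geometric Langlands correspondence for $GL_n$ compares sheaves on the stack $\Loc$ of rank $n$ flat connections with $\cD$-modules on the stack $\Bun$ of rank $n$ vector bundles. In characteristic zero it was conjectured in \cite{BD}, made precise in \cite{AG}, and proved in the series of papers that ends with \cite{GR}.

In characteristic $p$, a connection has a spectral curve, defined by its $p$-curvature. In \cite{BB}, the correspondence for crystalline $\cD$-modules is proved over the locus of smooth spectral curves. In \cite{Gr}, it is extended to integral spectral curves. Generic versions are obtained for reductive groups in \cite{CZ}, in the quantum setting in \cite{Tr}, and with tame ramification in \cite{Sh}. All of these results remove part of the Hitchin base. They do not cover reducible connections or connections with nilpotent $p$-curvature.

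The analogous problem for Higgs bundles is posed in \cite{DP}. Fourier--Mukai duality is proved for integral spectral curves in \cite{Ar}, and for fine compactified Jacobians of reduced curves in \cite{MRV}. Partial constructions of the kernel over non-reduced curves are given in \cite{Li} and \cite{Fa}. A conjecture for the semistable stack is formulated in \cite{PT}. It is proved in \cite{To1} for $n=2$ and reduced spectral curves, and in \cite{To2} for spectral curves with singularities of type $A$.

\subsection{The correspondence on the whole stack}
The purpose of this paper is to remove the localization from the unramified correspondence. Throughout, $n\geq2$, the genus of $X$ is $g\geq 2$, and $(n,g)\neq(2,2)$.

Let $\M=T^*\Bun$ be the stack of all Higgs bundles, $B$ the Hitchin base, and $B^{0}\subset B$ the locus of smooth spectral curves. In characteristic $p$, crystalline $\cD$-modules on $\Bun$ are twisted sheaves on the Frobenius twist $\M^{(1)}$. We write $D(\Bun,\cD)$ for the quasi-coherent derived category of these twisted sheaves. The kernel of \cite{BB} is a twisted line bundle $\cP^0$ on the part of $\Loc\times_{B^{(1)}}\M^{(1)}$ that lies over $(B^0)^{(1)}$. Let $\on{H}$ be the Hecke functor and $\E_{\nabla}$ the universal connection.

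\begin{theorem}\label{thm: kernel}
Let $p>n$. Then $\cP^0$ extends to a maximal Cohen--Macaulay twisted sheaf $\cP$ on $\Loc\times_{B^{(1)}}\M^{(1)}$. The extension is unique up to isomorphism, and $\on{H}(\cP)\cong\cP\otimes\E_\nabla$.
\end{theorem}

For a stack $\mathcal Y$, let $\Dfl(\mathcal Y)\subset D_{qc}(\mathcal Y)$ be the thick subcategory generated by the sheaves $a_*A$, where $a:T\to\mathcal Y$ is smooth, $T$ is affine of finite type, and $A$ is a flat $\OO_T$-module. This will be the spectral category.

On the automorphic side, we consider the $\cD$-modules $\V_{\ell,m}$ induced from the bundles $\K_\ell\otimes\E_{x_1}\otimes\dots\otimes\E_{x_m}$. Here $\E$ is the universal bundle, the $x_i$ are distinct variable points, and $\K_\ell$ is an explicit line bundle. A commutative algebra $\A$ of differential operators acts on $\V_{\ell,m}$, and $\on{Spec}\A$ has an open subset $\on{Op}_{\ell,m}$ that classifies opers with $m$ apparent singularities (see Section \ref{section: opers}). Let $D^{\mathrm{BD}}(\Bun)\subset D(\Bun,\cD)$ be the thick subcategory generated by the modules $\V_{\ell,m}\otimes_\A A$, where $A$ is a flat module over an affine open subset of $\on{Op}_{\ell,m}$. Our main result is:

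\begin{theorem}\label{thm: main}
Let $p>2n^3g$. The Fourier--Mukai functor with kernel $\cP$ is fully faithful on $\Dfl(\Loc)$, and gives an equivalence
\[
\Phi_{\cP}:\Dfl(\Loc)\xrightarrow{\ \simeq\ }D^{\mathrm{BD}}(\Bun).
\]
It takes the tensor product with $\E_\nabla$ to the Hecke functor.
\end{theorem}

We regard complexes on an open substack as complexes on the whole stack, by derived direct image.

\begin{corollary}\label{cor: perf}
Let $p>2n^3g$, and let $U\subset\Loc$ be a quasi-compact open substack whose points have tori as automorphism groups. Then $\Phi_\cP$ is fully faithful on $\on{Perf}(U)$.
\end{corollary}

The condition holds for every connection with reduced spectral curve and for every connection with only scalar endomorphisms, whether stable or not.

We deduce Theorem \ref{thm: main} from its analogue for Higgs bundles, which also holds in characteristic zero. Let $P$ be the reflexive extension of the Poincar\'e line bundle to $\M\times_B\M$.

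\begin{theorem}\label{thm: Higgs}
Let $k$ have characteristic $0$ or $p>2n^3g$. Then $P$ is maximal Cohen--Macaulay, and $\Phi_P:\Dfl(\M)\to D_{qc}(\M)$ is fully faithful. In characteristic zero, $\Phi_P$ is therefore fully faithful on $\on{Perf}(U)$ for every quasi-compact open substack $U\subset\M$.
\end{theorem}

These are statements about the tempered part of the correspondence. As in characteristic zero, the constant $\cD$-module is orthogonal to the image (Remark \ref{remark: constant}). We do not prove an ind-coherent version that would account for it. In characteristic $p$, we also do not prove Corollary \ref{cor: perf} for arbitrary $U$.

\subsection{Summary of the proof}
When $p>n$, every connection is an oper with simple apparent singularities, so the schemes $\on{Op}_{\ell,m}$ cover $\Loc$. We compute $\on{H}(\V_{\ell,m})$ from its associated graded sheaf. This computation produces the algebra $\A$ and identifies $\V_{\ell,m}$ with $\cP$ over $\on{Op}_{\ell,m}$. An induced module is visibly Cohen--Macaulay, and Theorem \ref{thm: kernel} follows. For $m=0$, the filtration on the Hecke transform is due to Bezrukavnikov and Travkin \cite{BT}; see also \cite{EFK}. The use of opers with apparent singularities goes back to Beilinson and Drinfeld, see \cite{Fr}.

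Next we treat stable points of degree prime to $n$. A stable connection needs at most $2n^2g$ apparent singularities, and passing to the Frobenius twist divides their effect on weights by $p$. This gives a sharp bound for the weights of its eigensheaf along every Harder--Narasimhan stratum. The method of \cite{Te} and \cite{HL} then reduces the computation of $\on{Ext}$ groups to a smooth moduli space, where the support argument of \cite{BM} and \cite{Ar} applies.

That argument fails at strictly semistable and unstable points. We reach them by using the Hecke property of $P$ in both variables. It implies that full faithfulness at a point of $\M$ is preserved by elementary modifications of that point. Every Higgs bundle can be modified to a stable one of degree $-1$, so we obtain all points. A finiteness theorem allows us to pass from points to charts.

\subsection{Structure of the article}
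In Section \ref{section: Higgs}, we study the Hecke correspondence for Higgs bundles. In Section \ref{section: opers}, we construct the algebra $\A$ and prove Theorem \ref{thm: kernel}. In Section \ref{section: weights}, we compare $\cP$ with $P$ and prove the weight estimates. In Section \ref{section: main}, we prove the remaining results.

\subsection{Notations and definitions}
We put $K=\Omega_X$ and $N=n^2(g-1)+1=\dim B$. As in \cite{BB}, all stacks are classical. The universal spectral curve $\Sigma\subset B\times T^*X$ has equation $f(x,y)=0$, and its fibers have arithmetic genus $N$. We identify Higgs bundles with their spectral sheaves. The degree of a Higgs bundle is that of its underlying bundle. A superscript $0$ denotes the part of a stack that lies over $B^0$. An open substack is \emph{big} if its complement has codimension at least two. We abbreviate maximal Cohen--Macaulay to MCM.

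\section{Hecke modifications of Higgs bundles}\label{section: Higgs}
In this section $k$ has characteristic $0$ or $p>n$.

\subsection{Basic constructions}\label{subsection: charts}
Fix a quasi-compact open substack of $\Bun$ and a sufficiently large reduced divisor $D$. The bundles in this substack, trivialized along $D$, form a smooth scheme $Y$. The group $\Gamma=\prod_D GL_n$ acts on $Y$, and the scalars act trivially. Put $\mathfrak g=\on{Lie}(\Gamma)$ and $\mathfrak g_0=\mathfrak g/k$. The cotangent space of $Y$ at $G$ is $H^0(\mathcal End(G)\otimes K(D))$. The corresponding open part of $\M$ is $[\mu^{-1}(0)/\Gamma]$, where $\mu:T^*Y\to\mathfrak g_0^*$ is the moment map.

The nilpotent cone is isotropic (\cite{Gi}; see \cite[\S5.1]{Sh} for characteristic $p$). Hence the components of $\mu$ form a regular sequence, $\M$ is a local complete intersection of dimension $2N-1$, and $\M\to B$ is flat. If $\Sigma_b$ is reduced, line bundles are dense in the fiber over $b$. If $\Sigma_b$ is integral, this fiber is integral in each degree. See \cite{AIK} and \cite{MRV0}.

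The non-integral spectral curves are unions of curves of degrees $n_1$ and $n_2=n-n_1$. Such unions are generically reduced, and have codimension $2n_1n_2(g-1)-1\geq3$ in $B$. Higgs bundles with only scalar endomorphisms are smooth points of $\M$. So the singular locus of $\M$ has codimension at least four. By \cite[XI.3.14]{SGA2}, every scheme smooth over $\M$ is locally factorial.

\subsection{The Hecke correspondence}
Let $Z$ classify \emph{elementary modifications}, that is, inclusions $G\subset G'$ of Higgs bundles whose quotient $L$ has length one. The quotient is supported at a point $s\in T^*X$ over $x\in X$. We have two maps
\[
\alpha=(G,x),\quad\beta=(G',x):Z\longrightarrow\M\times X,
\]
both of which factor through $\M\times_B\Sigma$. They are exchanged by the involution $\iota(G)=G^\vee\otimes K^{1-n}$, which inverts line bundles on spectral curves. Over $\M\times T^*X$, the stack $Z$ is cut out in the projective bundle of lines $L\subset G_x\otimes K_x^{-1}$ by the $n$ equations $(y-\phi)L=0$, where $\phi$ is the Higgs field.

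\begin{lemma}\label{lemma: small}
These equations form a regular sequence. On a big open substack of $Z$, the map to $\M\times_B\Sigma$ is an open embedding.
\end{lemma}
\begin{proof}
The map is an isomorphism where $y-\phi$ has corank one. If the corank is $j\geq2$, then $f,\partial_yf,\dots,\partial_y^{j-1}f$ and $\partial_xf$ vanish at $s$. Since $K$ is globally generated and $K^n$ is very ample, these conditions define an affine bundle over $T^*X$ of codimension $j+1$ in $B\times T^*X$. Its generic curve is reduced, because it contains unions of $n$ distinct sections through $s$. By flatness and density of line bundles, the corank $j$ locus has codimension at least $j+2$ in $\M\times T^*X$. The fibers over it have dimension $j-1$, so its preimage has dimension at most $\dim\M-1$. The expected dimension of $Z$ is $\dim\M+1$.
\end{proof}

Thus $\alpha$ and $\beta$ are proper local complete intersection morphisms. The dualizing sheaf of each is the pull-back of $K^{n-1}$, as one sees on a big open substack. We define endofunctors of $D_{qc}(\M\times X)$ by
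\[
\sH=R\alpha_*L\beta^*,\quad \sH^\vee=K^{n-1}\otimes R\beta_*L\alpha^*,\quad \sW=\E\otimes-,\quad\sW^\vee=\E^\vee\otimes-.
\]
The functor $\sH^\vee$ is left and right adjoint to $\sH$, and likewise for $\sW$. The algebra $\OO_\Sigma$ acts on all four functors. We apply them to sheaves on $\M$ after pulling back to $\M\times X$.

Fix an affine open $X^\circ\subset X$. Let $Q$ be the affine variety of $m$ ordered distinct points $x_i\in X^\circ$, and put
\[
\W=\E_{x_1}\otimes\dots\otimes\E_{x_m}\quad\text{on }\M\times Q.
\]
Let $\on{Spec}R$ classify $b\in B$ together with points $s_i=(x_i,y_i)\in\Sigma_b$ lying over a point of $Q$. The ring $R$ is flat of degree $n^m$ over $\OO(B\times Q)$. It is a domain, since the generic spectral curve is smooth and connected. It acts on $\W$, with $y_i$ acting by the Higgs field on the $i$-th factor. This action is torsion free, since $\W$ is flat over $B\times Q$.

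Let $J$ be the $R\otimes\OO_X$-module that equals $R\otimes_{\OO(B)}\OO_\Sigma$ away from the divisors $x=x_i$, and near $x=x_i$ has the basis
\begin{equation}\label{eq: basis}
1,\ y,\ \dots,\ y^{n-2},\ g_i/t,\qquad t=x-x_i,\quad g_i=f(x_i,y)/(y-y_i).
\end{equation}

\begin{lemma}\label{lemma: insertions}
There is a natural isomorphism $\sH(\W)\cong\W\otimes_RJ$.
\end{lemma}
\begin{proof}
The Koszul resolution of $\OO_Z$ shows that $\OO_Z$ and $L$ have no higher direct images under $\alpha$. Near $x=x_i$, there is an exact sequence
\[
0\to\alpha^*\E_{x_i}\to\beta^*\E_{x_i}\to L|_{x=x_i}\to0,
\]
and the other factors of $\W$ are unchanged. So $\sH(\W)$ is a sheaf. It is reflexive by Lemma \ref{lemma: small}. Away from the divisors $x=x_i$, it equals $\W\otimes\OO_\Sigma$. Where $\Sigma$ is \'etale over $x_i$, we have $G'=G(s)$, so the eigenline at $s_i$ acquires a simple pole along $s=s_i$. There we also have $J=\OO_\Sigma(s_i)$. Hence the two reflexive sheaves agree on a big open substack.
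\end{proof}

\subsection{The Poincar\'e sheaf}
An \'etale neighborhood $B'\to B$ will always be connected, affine, and so small that the components of its discriminant divisor are principal. By a \emph{parameter stack} we mean a locally factorial local complete intersection $\mathcal T$, flat over $B$, whose prime divisors over the discriminant are principal. Examples are $B'$ and $\M\times_BB'$.

\begin{lemma}\label{lemma: extension}
Let $\mathcal T$ be a parameter stack.
\begin{enumerate}
\item Let $\mathcal Y$ be $\mathcal T\times_B\M$, $\mathcal T\times_B\M\times_B\Sigma$ or $\mathcal T\times_BZ$, equipped with a $\mathbb G_m$-gerbe. Every twisted line bundle on $\mathcal Y^0$ has a reflexive extension to $\mathcal Y$, unique up to isomorphism.
\item A line bundle $\Lambda$ on $(\mathcal T\times_B\M)^0$ with $\beta^*\Lambda\cong\alpha^*\Lambda$ is the pull-back of a line bundle on $\mathcal T$.
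\end{enumerate}
\end{lemma}
\begin{proof}
Line bundles and smooth points on integral spectral curves define a big open substack of $\mathcal Y$. In each degree, it is smooth over $\mathcal T$ with geometrically integral fibers. So $\mathcal Y$ is normal, and its prime divisors over the discriminant come from $\mathcal T$ and are principal. Extending across these divisors proves (1).

For (2), work on a geometric fiber, with spectral curve $C$. The hypothesis implies that $\Lambda$ has trivial pull-back under each map $C^j\to\on{Pic}(C)$, $(s_i)\mapsto G(\sum s_i)$. For large $j$, this pull-back is injective on the Picard group of the target component. So in each degree $\Lambda$ comes from a line bundle on $\mathcal T^0$. By the hypothesis, these line bundles are all isomorphic. They extend to $\mathcal T$ by local factoriality.
\end{proof}

Let $P^0$ be the Deligne pairing on $(\M\times_B\M)^0$, and let $P$ be its reflexive extension. By Lemma \ref{lemma: extension}, $P$ is invariant, up to isomorphism, under $\iota\times\iota$ and under the exchange of the factors. We write $\E_1$ for the universal Higgs bundle of the first factor, and let $\sH$ act on the second. The identity $\langle F,G(s)\rangle=\langle F,G\rangle\otimes F_s$ says that $\sH(P^0)\cong P^0\otimes\E_1$.

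\section{Opers with apparent singularities}\label{section: opers}
In this section $k$ has characteristic $p>n$.

\subsection{$\cD$-modules and the Hecke functor}
On a chart $Y$ as in Section \ref{subsection: charts}, a $\cD$-module on $\Bun$ is a $\Gamma$-equivariant $D_Y$-module on which the two actions of $\mathfrak g$ agree. The algebra $D_Y$ is Azumaya over $T^*Y^{(1)}$. This identifies $\cD$-modules with twisted sheaves on $\M^{(1)}$ \cite[Theorem 2.3]{Tr}.

Let $\mathcal H$ classify inclusions of bundles $G\subset G'$ of colength one. We again write $\alpha,\beta$ for its two maps to $\Bun\times X$, and $\omega$ for the relative canonical bundle of $\alpha$. The Hecke functor is
\[
\on{H}(M)=R\alpha_*(\Omega^\bullet_\alpha\otimes\beta^*M)[n-1].
\]
The cotangent correspondence of $\mathcal H$ is $Z$, and Lemma \ref{lemma: small} shows that it carries no higher Tor sheaves. We therefore have two standard descriptions of $\on H$.
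\begin{enumerate}
\item[(H1)] On twisted sheaves, $\on H$ is $R\alpha_*L\beta^*$ for $Z^{(1)}$, formed using a fixed equivalence between the gerbes on $Z^{(1)}$ \cite[\S3 and \S5]{BB}.
\item[(H2)] If $M$ has a good filtration, then $\on H(M)$ is a filtered complex with associated graded $R\alpha_*(\omega\otimes L\beta^*\gr M)$, computed on $Z$ (\cite{La}, \cite[\S3]{BT}).
\end{enumerate}

For a line bundle $\ell$ on $X$, put
\[
\K_\ell=\det R\Gamma(G)^{-n}\otimes\det R\Gamma(\det G\otimes\ell\otimes K^{1-n}).
\]
Since $\omega=L^n\otimes\det G_x^{-1}\otimes K^n$, we have
\begin{equation}\label{eq: K}
\omega\otimes\beta^*\K_\ell\cong\alpha^*(\K_\ell\boxtimes\ell).
\end{equation}

We use two known theorems. By \cite[\S\S4--5]{BB}, there is a twisted line bundle $\cP^0$ on $(\Loc\times_{B^{(1)}}\M^{(1)})^0$ with $\on H(\cP^0)\cong\cP^0\otimes\E_\nabla$.\footnote{The two usual normalizations of the direct image differ by $\omega^{(1)}$. By \eqref{eq: K}, tensoring with $\K_{\OO}^{(1)}$ intertwines the resulting Hecke functors.} By \cite[Theorem 1.1]{Gr} and its proof, $D_X$ splits on $\Sigma^{(1)}$ \'etale locally over $B^{(1)}$, and tensoring with a splitting identifies $\M^{(1)}$ with $\Loc$. In particular, $\Loc$ is a parameter stack over $B^{(1)}$, and it is integral in each degree divisible by $p$.

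\subsection{The modules $\V_{\ell,m}$}
Fix $\ell$ and $m\geq N$ such that
\begin{equation}\label{eq: degree}
n\deg\ell-n(n-1)(g-1)+m=pe
\end{equation}
for an integer $e$. The left side is the weight of the scalars on the bundle $\K_\ell\otimes\W$ over $\Bun\times Q$. So the difference of the two actions of $\mathfrak g$ on $D_Y\otimes\K_\ell\otimes\W$ is an action of $\mathfrak g_0$. We define $\V=\V_{\ell,m}$ to be its coinvariants. This is an $\OO_Q$-linear $\cD$-module on $\Bun$.

The components of $\mu$ form a regular sequence, so the Chevalley complex
\begin{equation}\label{eq: Chevalley}
D_Y\otimes\K_\ell\otimes\W\otimes\Lambda^\bullet\mathfrak g_0
\end{equation}
resolves $\V$, and $\gr\V=\K_\ell\otimes\W$ on $\M\times Q$. As $\gr\V$ is Cohen--Macaulay, $\V$ is an MCM twisted sheaf on $\M^{(1)}\times Q$. Its rank as a twisted sheaf is $p^Nn^m$.

For a connection $E$ and a map $v:\ell\to E$, we call $v\wedge\nabla v\wedge\dots\wedge\nabla^{n-1}v$ the Wronskian of $v$.

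\begin{prop}\label{prop: V}
There are a commutative $\OO(Q)$-subalgebra $\A\subset\on{End}(\V)$, a family of connections $E$ over $\on{Spec}\A$, and a map $v:\ell\to E$ with Wronskian divisor $\sum x_i$, with the following properties.
\begin{enumerate}
\item There is an $\A$-linear isomorphism $\on H(\V)\cong\V\otimes_\A E$.
\item $\A$ is generated by the coefficients of the monic operator of order $n$ that kills $v$. For the order filtrations, $\gr\A=R$ and $\gr E=J\otimes\ell$.
\item $\V$ is an MCM twisted sheaf of rank one on $\on{Spec}\A\times_{B^{(1)}}\M^{(1)}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} We construct a basis of $\on H(\V)$. By (H2), \eqref{eq: K} and Lemma \ref{lemma: insertions}, $\on H(\V)$ is a filtered $\cD$-module with associated graded $\gr\V\otimes_RJ\otimes\ell$. The lowest term of its filtration gives a map $v:\V\boxtimes\ell\to\on H(\V)$. Choose a local coordinate on $X$ and a trivialization of $\ell$. The map $\partial^jv$ has symbol $y^j$. So, away from the divisors $x=x_i$, the maps $v,\dots,\partial^{n-1}v$ identify $\on H(\V)$ with $(\V\boxtimes\OO_X)^{\oplus n}$.

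Near $x=x_i$, reduce modulo $t$. By \eqref{eq: basis}, the maps $v,\dots,\partial^{n-2}v$ give a strictly filtered embedding of $\V^{\oplus(n-1)}$, and the filtration of the cokernel begins in degree $n-1$. The map from $\V$ to this cokernel given by $\partial^{n-1}v$ has symbol $t\cdot(g_i/t)=0$. It therefore kills the generating subsheaf $\K_\ell\otimes\W$, and is zero. We obtain a unique operator
\[
M=\partial^{n-1}+b_1\partial^{n-2}+\dots+b_{n-1},\qquad b_j\in\on{End}(\V),
\]
with $Mv\equiv0$ modulo $t$. Here endomorphisms act by precomposition. Each $b_j$ has order at most $j$, and the symbol of $M$ is $g_i$. With $w=t^{-1}Mv$, the maps
\begin{equation}\label{eq: quantum basis}
v,\ \partial v,\ \dots,\ \partial^{n-2}v,\ w
\end{equation}
lift \eqref{eq: basis}, so they form a basis of $\on H(\V)$ near $x=x_i$.

Let $\mathbf L=\partial^n+a_1\partial^{n-1}+\dots+a_n$ be the operator that kills $v$ away from the $x_i$. Each $a_j$ has order at most $j$, and the symbol of $\mathbf L$ is $f$. Writing $\partial w=cw+\sum_{j\leq n-2}c_j\partial^jv$, we find
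\begin{equation}\label{eq: L}
\mathbf L=(\partial-t^{-1}-c)M-t\sum c_j\partial^j.
\end{equation}
So $\mathbf L$ has simple poles. Monic operators on $\ell$ with simple poles at the $x_i$ form an affine bundle $\mathbf A$ of finite rank over $Q$. Thus $\mathbf L$ has finitely many coefficients in $\on{End}(\V)$. Let $\A$ be the $\OO(Q)$-algebra they generate. It contains the $b_j$, which up to sign are residues of $\mathbf L$.

\emph{Step 2.} We show that $\A$ is commutative. Let $x\neq x'$ be variable points distinct from the $x_i$. Modifications at $x$ and $x'$ commute, so $\on H_x\on H_{x'}\cong\on H_{x'}\on H_x$. The maps $\on H_x(v_{x'})\circ v_x$ and $\on H_{x'}(v_x)\circ v_{x'}$ are both given by the natural map between the two copies of $\W$ on the double correspondence, together with an iterate of \eqref{eq: K}. The two iterates differ by an invertible function on $\Bun\times(X^2\setminus\Delta_X)$, which is constant on each component. Hence $\on H_x(v_{x'})\circ v_x$ is killed by $\mathbf L_{x'}$.

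Compare this relation with the one obtained by applying $\on H_x$ to $\mathbf L_{x'}v_{x'}=0$ and composing with $v_x$. We get
\[
\sum_{j=1}^n\on H_x(\partial_{x'}^{n-j}v_{x'})\circ\big(\on H_x(a_j(x'))\circ v_x-v_x\circ a_j(x')\big)=0.
\]
The maps $\on H_x(\partial_{x'}^{n-j}v_{x'})$ form a direct sum decomposition, so each term vanishes. Therefore
\[
\on H(a)\circ v=v\circ a\qquad\text{for all }a\in\A.
\]
This holds for all $x$, since $\on H(\V)$ is torsion free. The same identity then holds for each $\partial^jv$. Expanding $\partial^nv$ in the basis shows that $a$ commutes with every $a_j(x)$.

By \eqref{eq: L}, the functions $c$ and $c_j$ have coefficients in $\A$. So the $\A\otimes\OO_X$-span $E$ of our bases is stable under $\partial$. This proves (1). The Wronskian divisor is $\sum x_i$ by \eqref{eq: quantum basis}.

\emph{Step 3.} Filter $\A$ by giving the coefficients of $a_j$ degree at most $j$, and each $b_j$ degree at most $j$. The residue of $a_j$ is $-b_{j-1}$, with $b_0=1$. So the class of $a_j$ in degree $j$ is a section of $K^j$ without poles. The constant term of \eqref{eq: L} at $t=0$ gives the relation $f(x_i,y)=(y-\bar c)\bar M$ in the associated graded ring. This ring is therefore a quotient of $R$. The composite of the quotient map with the symbol map is the faithful action of $R$ on $\W$. So our filtration is the order filtration and $\gr\A=R$. This proves (2).

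\emph{Step 4.} Let $\psi$ be the $p$-curvature of $E$. The ring $\OO(B^{(1)})$ acts on $\V$ in two ways: through $\M^{(1)}$, and through the characteristic polynomial of $\psi$. Both give monic polynomials of degree $n$ in $\psi$ that kill $v$, by (H1) and by Cayley--Hamilton respectively. The map $(v,\psi v,\dots,\psi^{n-1}v)$ is injective on $(\V\boxtimes\OO_X)^{\oplus n}$. Indeed, its symbol is $(1,y^p,\dots,y^{p(n-1)})$, and the generic spectral cover is separable. So the two actions agree.

By (2), $\A$ is finite and flat of degree $p^Nn^m$ over $\OO(B^{(1)}\times Q)$. Hence $\on{Spec}\A\times_{B^{(1)}}\M^{(1)}$ is integral in each degree, and is finite and flat of degree $p^Nn^m$ over $\M^{(1)}\times Q$. Comparing ranks proves (3).
\end{proof}

\subsection{Covering $\Loc$ by opers}
Let $\on{Op}_{\ell,m}$ classify a connection $E$ with $H^1(X,E\otimes\ell^{-1})=0$, a point of $Q$, and a map $v:\ell\to E$ with Wronskian divisor $\sum x_i$. By \eqref{eq: degree}, $\deg E=pe$.

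\begin{prop}\label{prop: opers}
\mbox{}
\begin{enumerate}
\item $\on{Op}_{\ell,m}$ is smooth over $\Loc$. The family of Proposition \ref{prop: V} identifies it with an open subset of $\on{Spec}\A$.
\item The schemes $\on{Op}_{\ell,m}$ cover $\Loc$. The semistable connections of a given degree are covered by a single one with $m\leq2n^2g$.
\end{enumerate}
\end{prop}
\begin{proof}
The quotient of $\on{Op}_{\ell,m}$ by the symmetric group $S_m$ is open in the vector bundle $H^0(E\otimes\ell^{-1})$ over an open substack of $\Loc$. This bundle has rank $m-N+1$. So $\on{Op}_{\ell,m}$ is smooth over $\Loc$ and reduced of dimension $N+m$, and $S_m$ permutes its components transitively.

As in \eqref{eq: L}, a point of $\on{Op}_{\ell,m}$ determines an operator $\mathbf L$ with simple poles. One recovers $E$ as the quotient of $D_X^{\leq n}\otimes\ell$ by $\OO(-\sum x_i)\mathbf L$. So $\on{Op}_{\ell,m}\to\mathbf A$ is a monomorphism, while $\on{Spec}\A$ is closed in $\mathbf A$.

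Since $m\geq N$, a general effective divisor of degree $m$ on a smooth spectral curve is non-special. Thus $H^1(X,J)$ is a torsion $R$-module, and so $H^1(X,E\otimes\ell^{-1})$ is a torsion $\A$-module. The open set $T_0\subset\on{Spec}\A$ where it vanishes has dimension $N+m$ and maps to $\on{Op}_{\ell,m}$ over $\mathbf A$. This map is injective and $S_m$-equivariant, hence dominant. Therefore $\on{Op}_{\ell,m}\to\mathbf A$ factors through $T_0$, which proves (1).

For (2), suppose that
\begin{equation}\label{eq: jets}
H^1\big(X,E\otimes\ell^{-1}(-(n+1)x)\big)=0\qquad\text{for all }x\in X.
\end{equation}
This holds when $\ell$ is sufficiently negative. Since $n!$ is invertible, the map $v\mapsto(v,\nabla v,\dots,\nabla^nv)(x)$ is then onto $E_x^{n+1}$. The Wronskian has a multiple zero at $x$ when
\[
\det(v_0,\dots,v_{n-2},v_{n-1})=\det(v_0,\dots,v_{n-2},v_n)=0,
\]
and this condition has codimension two. So for general $v$ the zeros are simple and lie in $X^\circ$.

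Now let the connection be semistable. Consecutive Harder--Narasimhan slopes of the bundle $E$ differ by at most $2g-2$, since a larger gap would give a $\nabla$-stable destabilizing subbundle. Hence the smallest slope is at least $\deg E/n-(n-1)(g-1)$. Choose $\ell$ with
\[
(n+1)g<\deg E/n-\deg\ell\leq(n+1)g+1.
\]
Then \eqref{eq: jets} holds, and $m\leq n(n+1)g+n+n(n-1)(g-1)\leq2n^2g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: kernel}}
Let $\cP$ be the reflexive extension of $\cP^0$ given by Lemma \ref{lemma: extension}(1). A small affine open $T\subset\on{Op}_{\ell,m}$ is a parameter stack. Over smooth spectral curves, $\cP_T$ and $\V\otimes_\A\OO_T$ are twisted line bundles with the same Hecke eigenvalue. By Lemma \ref{lemma: extension}, there is a line bundle $\Lambda$ on $T$ with
\begin{equation}\label{eq: P and V}
\cP_T\cong\V\otimes_\A\Lambda.
\end{equation}
These charts cover $\Loc$. So, by Proposition \ref{prop: V}, both $\cP$ and $\on H(\cP)$ are MCM sheaves. The rank one sheaves $\on H(\cP)$ and $\cP\otimes\E_\nabla$ are isomorphic over smooth spectral curves. By Lemma \ref{lemma: extension}(1), they are isomorphic. \qed

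\section{Weights of the Poincar\'e sheaf}\label{section: weights}

\subsection{Comparison of the two kernels}
\begin{prop}\label{prop: comparison}
Let $p>n$ and $b\in B^{(1)}(k)$. Over an \'etale neighborhood $B'$ of $b$, there are an isomorphism $\Loc\cong\M^{(1)}$ and a twisted line bundle $\mathfrak L$ on $\M^{(1)}$ with the following properties.
\begin{enumerate}
\item Tensoring with $\mathfrak L$ identifies $\sH$ with $\on H$.
\item $\cP\cong P\otimes(\Lambda\boxtimes\mathfrak L)$ for a line bundle $\Lambda$, where $P$ is the Poincar\'e sheaf of $X^{(1)}$.
\item Over $b$, stable Higgs bundles of degree $e$ correspond to stable connections of degree $pe$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a splitting of $D_X$ on the spectral curve over $B'$. It takes a coherent sheaf $F$ on $\Sigma^{(1)}_b$ to a $D_X$-module $E$. The function $\deg E-p\deg F$ is additive in $F$, divisible by $p$, and zero on skyscraper sheaves. So it is determined by its values on the structure sheaves of the reduced irreducible components. We can make it vanish by twisting the splitting by a line bundle with suitable degrees on these components. This gives (3).

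Restrict $\cP^0$ to the section of $\Loc$ that corresponds to $\OO_\Sigma$, and let $\mathfrak L$ be the reflexive extension. It is invertible by local factoriality. By (H1), $\mathfrak L$ and the splitting turn $\on H$ into $R\alpha_*(\Lambda'\otimes L\beta^*-)$ for some line bundle $\Lambda'$ on $Z^{(1)}$. The Hecke property of $\cP^0$ makes $\Lambda'$ trivial over smooth spectral curves. So $\Lambda'$ is trivial by Lemma \ref{lemma: extension}(1), which gives (1). Now $\cP\otimes\mathfrak L^{-1}$ and $P$ have the same eigenvalue over smooth spectral curves, and Lemma \ref{lemma: extension} gives (2).
\end{proof}

\subsection{The weight estimate}\label{subsection: estimate}
Let $z=G_1\oplus G_2$ be a direct sum of non-zero Higgs bundles of ranks $n_1,n_2$ and degrees $d_1,d_2$. Choose a chart $Y$ and a trivialization along $D$ adapted to the decomposition. The group $\mathbb G_m$ that scales $G_1$ then fixes $z\in T^*Y$. Put
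\[
r=n_1n_2\deg D,\qquad c=r+n_1n_2(g-1),\qquad\Delta=n_2d_1-n_1d_2.
\]
The parts of weight $\pm1$ have dimension $r$ in $\mathfrak g_0$, dimension $c\pm\Delta$ in the cotangent space of $Y$, and dimension $2c$ in the cotangent space of $T^*Y$. For a coherent sheaf $M$ on $\M$, we write
\[
\on{Tor}(M,z)=\bigoplus_i\on{Tor}_i^{\OO_{T^*Y}}(M,k(z)).
\]

\begin{prop}\label{prop: three properties}
Let $k$ have characteristic $0$ or $p>2n^3g$.
\begin{enumerate}
\item $P$ is MCM. There are $\OO_\Sigma$-linear isomorphisms $\sH(P)\cong P\otimes\E_1$ and $\sH^\vee(P)\cong P\otimes\E_1^\vee$.
\item Let $F,F'$ be stable Higgs bundles with the same spectral curve and the same degree $e$, prime to $n$. Then the derived fibers $P_F,P_{F'}$ are sheaves. Any two weights of $\on{Tor}(P_F\oplus P_{F'},z)$ differ by less than $2c$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin in characteristic $p$, where we may take the curve to be $X^{(1)}$. Part (1) follows from Theorem \ref{thm: kernel} and Proposition \ref{prop: comparison}, using $\iota\times\iota$ for the last isomorphism. Since $P$ is MCM, it is flat over the smooth locus of either factor. So $P_F$ is a sheaf.

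Take $\ell$ and $m\leq2n^2g$ as in Proposition \ref{prop: opers}(2), for the degree $pe$. The fiber of $D_Y$ at $z\in T^*Y^{(1)}$ is $\on{End}(\mathfrak S)$, where $\mathfrak S=k[u_j]/(u_j^p)$ and the $u_j$ are homogeneous coordinates on $Y$. Thus
\[
\on{Tor}_*^{\OO_{T^*Y^{(1)}}}(\V,k(z))=\mathfrak S\otimes U
\]
for a graded vector space $U$. On both $\V$ and $\mathfrak S$, the derivative of the $\mathbb G_m$-action is the action of the corresponding vector field. So every weight of $U$ has the form $pu$ with $u\in\mathbb Z$.

By \eqref{eq: Chevalley}, $pu$ is a sum of one weight from each of the following:
\[
\begin{array}{ll}
\mathfrak S^\vee: & [-(p-1)(c+\Delta),\ (p-1)(c-\Delta)],\\
\Lambda^\bullet\mathfrak g_0: & [-r,r],\\
\K_\ell: & -\Delta+n_1(pe-m)/n,\\
\W: & [0,m].
\end{array}
\]
The third line follows from Riemann--Roch and \eqref{eq: degree}. Since $r\leq c$ and $(n-1)m<p$, we get
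\[
\Big|u+\Delta-\frac{en_1}{n}\Big|\leq c+\frac{(n-1)m}{np}<c+\frac1n.
\]
The left side lies in $\frac1n\mathbb Z$ and is not an integer. Hence it is less than $c$.

By \eqref{eq: P and V}, the fiber of $\cP$ at a stable connection is $\V\otimes^L_\A k$ at a smooth point of $\on{Spec}\A$. It therefore satisfies the same bound. On the completion at $z$, the module $\mathfrak S$ lifts to an equivariant splitting of $D_Y$. Along $\M^{(1)}$, this splitting differs from $\mathfrak L$ by a character that does not depend on $F$. The Frobenius twist divides weights by $p$, so (2) follows from Proposition \ref{prop: comparison}.

In characteristic zero, spread out $X$, a quasi-compact part of $\M\times_B\M$, and $P$ over a finitely generated subring of $k$. After localizing this ring, the fibers of the sheaf are reflexive, so they are the Poincar\'e sheaves of the fibers. By generic flatness, $P$ and $\sH(P)$ are MCM sheaves, because this holds at general closed points. Lemma \ref{lemma: extension} then gives (1). For (2), spread out $F$, $F'$, $z$ and $D$ as well. The Tor modules are generically free, so they have the same weights as at a general closed point.
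\end{proof}

\subsection{Harder--Narasimhan strata}
Stratify the component $\M^d$ of degree $d$ by the slope and rank of the maximal destabilizing Higgs subbundle, ordered lexicographically. We get quasi-compact open substacks $V_0\subset V_1\subset\cdots$ that exhaust $\M^d$, where $V_0$ is the semistable locus.

The stratum $\cS=V_j\setminus V_{j-1}$ classifies extensions $0\to G_1\to G\to G_2\to0$. Here $G_1$ is semistable of fixed rank and degree, and all subobjects of $G_2$ have smaller slope. Let $\pi:\cS\to\mathcal Z$ be the map to the stack of pairs $(G_1,G_2)$. We identify a point of $\mathcal Z$ with $z=G_1\oplus G_2$.

The next lemma is a form of the quantization theorems of \cite{Te} and \cite{HL}. We include a proof that works in every characteristic.

\begin{lemma}\label{lemma: strata}
\mbox{}
\begin{enumerate}
\item Let $T$ be an affine $B$-scheme of finite type. The cohomology groups of a coherent sheaf on $T\times_BV_j$ are finitely generated $\OO(T)$-modules.
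\item Let $M,M'$ be coherent on $V_j$, and let $D$ be sufficiently large. Suppose that, for each $z\in\mathcal Z$, any two weights of $\on{Tor}(M\oplus M',z)$ differ by less than $2c$. Then $\RHom_{V_j}(M,M')\cong\RHom_{V_{j-1}}(M,M')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Locally on $\mathcal Z$, represent $\RHom(G_2,G_1)$ by a complex of bundles $W^0\to W^1\to W^2$ of weight one. Then $\cS=[C/W^0]$, where $C\subset W^1$ is the cone of cocycles. Functions on $C$ and $W^0$ have non-positive weights. For a coherent sheaf $\mathcal N$ on $\cS$, the cobar complex of $W^0$ acting on $\mathcal N|_C$ computes $R\pi_*\mathcal N$. So each weight component of $R^i\pi_*\mathcal N$ is coherent, and its weight is at most the largest weight of $\mathcal N|_C$. Only weight zero contributes to cohomology on $\mathcal Z$.

Let $\widetilde\cS$ be the analogous stratum in the smooth stack $[T^*Y/\Gamma]$ of Higgs bundles with poles on $D$. It meets $\M$ in $\cS$. For large $D$, deformations of filtered Higgs bundles with poles are unobstructed, so $\widetilde\cS$ is smooth along $\cS$. Its normal bundle $\nu$ has rank $2c-r$ and weight $-1$ at $z$. On the ambient stack, $R\Gamma_\cS M'$ has an exhaustive filtration with quotients
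\[
Q_i=M'|^L_{\widetilde\cS}\otimes\det\nu\otimes(\on{Sym}^i\nu^\vee)^\vee[r-2c],\qquad i\geq0.
\]
Let $b$ be the largest weight of $\on{Tor}(M',z)$. Functions on an equivariant chart of $\widetilde\cS$ at $z$ can be taken to have non-positive weights. So the cohomology sheaves of $Q_i$ are coherent on $\cS$, and near $z$ they have weights at most $b-2c+r-i$.

The same description holds with a parameter in $T$. Thus only finitely many $Q_i$ have non-zero cohomology, and this cohomology is computed from coherent sheaves on $T\times_B\mathcal Z$. The stack $\mathcal Z$ is a product of truncations in smaller rank, and the product of their Hitchin bases is finite over $B$. By induction on the rank and on $j$, (1) reduces to $V_0$. The stack $V_0$ is a GIT quotient stack whose moduli space is projective over $B$ \cite{Ni}. The claim then follows from finite generation of the cohomology of reductive groups \cite{TK}.

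For (2), let $a$ be the smallest weight of $\on{Tor}(M,z)$. The component $\mu_\xi$ of the moment map has the same weight as $\xi\in\mathfrak g_0$. Its differential at $z$ vanishes exactly when $\xi$ comes from an endomorphism of $z$. As $\on{Hom}(G_1,G_2)=0$, the $r$ equations of weight $-1$ are part of a coordinate system. Over the regular local ring that they define, the Tor groups of $M$ with $k(z)$ therefore have weights at least $a+r$. The remaining equations have non-negative weights. By the Shamash resolution \cite[\S7]{Ei}, the derived fiber of $M$ at $z$, computed on $\M$, also has weights at least $a+r$.

By graded Nakayama, $M|^L_C$ has near $z$ a free resolution with generators of weight at least $a+r$. Let $\mathcal N$ be a subquotient of a cohomology sheaf of some $Q_i$. Its weights are at most $b-2c+r<a+r$. Hence the sheaves $\mathcal Ext^*_\cS(M|^L_\cS,\mathcal N)$ have negative weights, and $\RHom_{V_j}(M,\mathcal N)=0$. The finitely many cohomology sheaves of $R\Gamma_\cS M'$ are unions of finite extensions of such $\mathcal N$. So $\RHom_{V_j}(M,R\Gamma_\cS M')=0$.
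\end{proof}

\section{Full faithfulness on the whole stack}\label{section: main}
In this section $k$ has characteristic $0$ or $p>2n^3g$, and $\Phi=\Phi_P$.

\subsection{Good objects}
Let $\mathcal C\subset D_{qc}(\M)$ be the thick subcategory generated by all $a_*A$, where $a:T\to\M$ is a map from an affine scheme of finite type and $A\in D_{qc}(T)$. Every $\Gamma$-torsor is Zariski locally trivial, so smooth maps $a$ already generate $\mathcal C$. By base change, $\Phi(a_*A)$ is the direct image of $P_T\otimes^LA$ from $T\times_B\M$, where $P_T$ is the derived pull-back. In particular, $\Phi\circ a_*$ commutes with direct sums.

\begin{definition}
An object $A'\in\mathcal C$ is \emph{good} if
\begin{equation}\label{eq: ff}
\RHom(A,A')\longrightarrow\RHom(\Phi A,\Phi A')
\end{equation}
is an isomorphism for all $A\in\mathcal C$. A point $F\in\M(k)$ is \emph{good} if $a_*\mathsf K$ is good whenever $a:T\to\M$ is a smooth affine chart and $\mathsf K$ is a perfect complex supported at a closed point over $F$.
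\end{definition}

Good objects form a thick subcategory, which is stable under $\iota$. For $x\in X(k)$, let $\sW_x$, $\sH_x$ and $\sH_x^\vee$ be the derived restrictions of our functors to $x$. They preserve $\mathcal C$.

\begin{lemma}\label{lemma: operators}
The functors $\sW_x$ and $\sH^\vee_x$ preserve good objects.
\end{lemma}
\begin{proof}
By Proposition \ref{prop: three properties}(1) and the symmetry of $P$, there are $\OO_\Sigma$-linear isomorphisms $\Phi\circ\mathsf F\cong\mathsf F'\circ\Phi$ for
\[
(\mathsf F,\mathsf F')=(\sW,\sH)\quad\text{and}\quad(\mathsf F,\mathsf F')=(\sH^\vee,K^{n-1}\otimes\sW).
\]
Each induces a morphism $\theta:\mathsf F'^L\circ\Phi\to\Phi\circ\mathsf F^L$ involving the left adjoints. If $\theta$ is invertible, then \eqref{eq: ff} for $(A,\mathsf F_xA')$ is identified with \eqref{eq: ff} for $(\mathsf F_x^LA,A')$, and the lemma follows.

It suffices to test $\theta$ on $a_*\OO_T$ for a smooth chart $T$. By naturality, $\theta$ is $\OO(T)$-linear. By Proposition \ref{prop: three properties}(1), it is then a map of MCM sheaves on $T\times_B\M\times X$. It is invertible over $B^0$, where $\Phi$ is an equivalence by Mukai's theorem \cite[\S2]{BB}. It is also invertible where $\Sigma\to B\times X$ is \'etale. Indeed, once this cover is split, $\mathsf F$ and $\mathsf F'$ are sums of $n$ equivalences, and $\OO_\Sigma$-linearity matches the summands. The union of these two open sets is big.
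\end{proof}

\subsection{Stable points}
For a field-valued point $F$ of $\M$, let $\delta_F$ be the direct image of the structure sheaf of the point. Then $\Phi(\delta_F)=P_F$.

\begin{lemma}\label{lemma: orthogonal}
Let $F'\in\M(k)$ be stable, and let $F\in\M(\kappa)$ for a field $\kappa\supset k$. If $F\not\cong F'_\kappa$, then $\RHom(\delta_F,\delta_{F'})=0$ and $\RHom(P_F,P_{F'})=0$.
\end{lemma}
\begin{proof}
The first complex vanishes because the fiber product of the two points is empty. Let $\mathbf H$ be the second complex. For a line bundle $\mathcal L$ on $X$, adjunction gives
\[
\RHom(\sH^\vee P_F,P_{F'}\boxtimes\mathcal L)\cong\RHom(P_F\boxtimes\OO_X,\sH P_{F'}\otimes\mathcal L).
\]
By Proposition \ref{prop: three properties}(1), this reads
\[
\mathbf H\otimes_\kappa R\Gamma(F\otimes\mathcal L)\cong\mathbf H\otimes_\kappa R\Gamma(F'_\kappa\otimes\mathcal L).
\]
The isomorphism is natural in $\mathcal L$ and compatible with the Higgs fields. Taking $\mathcal L=K^j$ for all large $j$, we get an isomorphism of Higgs sheaves $H^i(\mathbf H)\otimes F\cong H^i(\mathbf H)\otimes F'_\kappa$. If $H^i(\mathbf H)\neq0$, then $F$ is a summand of a finite sum of copies of $F'_\kappa$. Since $\on{End}(F'_\kappa)=\kappa$, this forces $F\cong F'_\kappa$.
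\end{proof}

\begin{prop}\label{prop: stable}
A stable Higgs bundle $F'$ of degree $e$ prime to $n$ is good.
\end{prop}
\begin{proof}
It suffices to show that $\delta_{F'}$ is good. This sheaf is both the sum and the product of its weight components $\delta_{F',w}$ for the scalar automorphisms. The functor $\Phi$ takes weight $w$ to a single component $\M^d$, with $d+w$ constant. So we may treat each weight separately. Since $\sW_x\delta_{F',w}\cong\delta_{F',w+1}^{\oplus n}$, Lemma \ref{lemma: operators} allows us to assume that $d$ is prime to $n$.

Residue fields generate $D_{qc}(T)$ as a localizing subcategory \cite{Ne}. So we need only check \eqref{eq: ff} for $A=\delta_F$. By Lemma \ref{lemma: orthogonal}, we are left with $A=A'=\delta_{F',w}$.

Let $\mathsf M_e$ and $\mathsf M_d$ be the moduli spaces of stable Higgs bundles. They are smooth of dimension $2N$, and projective and surjective over $B$. The sheaf $P$ defines a functor $\Phi^s$ between their twisted derived categories. Let $\mathsf C$ be the kernel on $\mathsf M_e\times\mathsf M_e$ of $(\Phi^s)^L\circ\Phi^s$. Its derived fiber at $(F,F')$ is dual to $\RHom_{\mathsf M_d}(P_F,P_{F'})$, so $\mathsf C$ has Tor-amplitude $[-2N,0]$. By Proposition \ref{prop: three properties}(2) and Lemma \ref{lemma: strata}(2),
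\begin{equation}\label{eq: restriction}
\RHom_{\M^d}(P_F,P_{F'})\cong\RHom_{\mathsf M_d}(P_F,P_{F'}).
\end{equation}
Both sides vanish if the spectral curves differ.

By Lemma \ref{lemma: orthogonal}, $\mathsf C$ is supported on the diagonal, which has codimension $2N$. The acyclicity lemma shows that $\mathsf C$ is a Cohen--Macaulay sheaf (cf.\ \cite[\S5]{BM}). The counit from $\mathsf C$ to the structure sheaf of the diagonal is an isomorphism over $B^0$, so it is injective. It is surjective because the identity of each $P_F|_{\mathsf M_d}$ is non-zero. Thus $\Phi^s$ is fully faithful, and \eqref{eq: restriction} finishes the proof.
\end{proof}

\subsection{Arbitrary points}
\begin{lemma}\label{lemma: propagate}
Let $G\subset G'$ be an elementary modification. Then $G$ is good if and only if $G'$ is good.
\end{lemma}
\begin{proof}
Using $\iota$, it suffices to pass from $G$ to $G'$. Let $x$ be the point of the modification. Choose a smooth affine chart $a:T\to\M$ and a non-zero perfect complex $\mathsf K$ supported at a closed point $t$ over $G$. Let $Z_T$ be the base change of $\alpha$ to the product of $T$ with an affine neighborhood of $x$. Put $\mathsf K'=L\alpha^*(\mathsf K\boxtimes k(x))$, and regard $\beta$ as a map $Z_T\to\M$. By Lemma \ref{lemma: operators}, the objects
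\[
R\beta_*(\beta^*\E^{\otimes j}\otimes\mathsf K'),\qquad j\geq0,
\]
are good.

The surjection $\beta^*\E\to L$ splits. Indeed, it is defined on the projective bundle containing $Z_T$, and the obstruction lies in the first cohomology of the relative tangent bundle, twisted by a line bundle from the affine base. The bundles $L^j$, $j\geq0$, generate $\on{Perf}(Z_T)$. Hence $R\beta_*(\mathsf N\otimes\mathsf K')$ is good for every perfect $\mathsf N$. Take $\mathsf N$ to be non-zero and supported at the point $\zeta=(t,G\subset G')$.

Now let $T'\to\M$ be a smooth affine chart with a closed point $t'$ over $G'$. On an \'etale neighborhood of $\zeta$, the map $\beta$ lifts to a map to $T'$ that takes $\zeta$ to $t'$. This lift is a local complete intersection morphism, by Lemma \ref{lemma: small}. So the direct image of $\mathsf N\otimes\mathsf K'$ is a non-zero perfect complex on $T'$ supported at $t'$. By the Hopkins--Neeman theorem \cite{Ne}, it generates the thick subcategory of all perfect complexes supported at $t'$.
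\end{proof}

\begin{prop}\label{prop: all points}
Every point of $\M(k)$ is good.
\end{prop}
\begin{proof}
Two Higgs bundles that are isomorphic at the generic point of $X$ contain a common subobject of finite colength. They are therefore joined by a chain of elementary modifications. By Proposition \ref{prop: stable} and Lemma \ref{lemma: propagate}, it suffices to show that each $F$ is generically isomorphic to a stable Higgs bundle of degree $-1$.

By the rational canonical form, $F$ is generically isomorphic to $\bigoplus_{j=1}^l\OO_{C_j}$ for spectral curves $C_1\supset\dots\supset C_l$. If $C$ is a spectral curve of degree $n'$, then $\OO_C$ has slope $-(n'-1)(g-1)$. It is stable, because its torsion free quotients are the structure sheaves of smaller spectral curves. Twisting the $\OO_{C_j}$ by line bundles from $X$, we obtain pairwise non-isomorphic stable Higgs bundles $G_j$ of degree zero.

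Choose $s\in C_l$ and a map $\bigoplus G_j\to k(s)$ that is non-zero on each summand. Let $G$ be its kernel. The non-zero subobjects of degree zero of $\bigoplus G_j$ are the partial sums, and none of them lies in $G$. So a non-zero subobject of $G$ of rank less than $n$ has degree at most $-1$, and slope less than $-1/n$. Thus $G$ is stable.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{lemma}\label{lemma: descent}
Let $U$ be a stack of finite type with affine diagonal and finite cohomological dimension. Let $a:T\to U$ be a smooth cover with $T$ affine. Then flat sheaves and perfect complexes on $U$ lie in the thick subcategory generated by the $a_*A$ with $A$ flat.
\end{lemma}
\begin{proof}
The sheaf $I=a_*\OO_T/\OO_U$ is flat, and $\OO_U$ has a right resolution by the sheaves $a_*a^*I^{\otimes j}$. Flat modules on $T$ have bounded projective dimension, so $\on{Ext}^j(I^{\otimes j},\OO_U)=0$ for large $j$. Hence $\OO_U$ is a summand of a finite truncation of the resolution. Now tensor with the given object.
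\end{proof}

A quasi-compact open substack of $\M$ or $\Loc$ has finite cohomological dimension if $k$ has characteristic zero, or if its stabilizers are tori \cite{HR}. In these cases its perfect complexes lie in $\Dfl$. So Corollary \ref{cor: perf} and the last statement of Theorem \ref{thm: Higgs} follow from full faithfulness on $\Dfl$.

\begin{proof}[Proof of Theorem \ref{thm: Higgs}]
By Proposition \ref{prop: three properties}, $P$ is MCM. Fix smooth affine charts $a:T\to\M$ and $a':T'=\on{Spec}R'\to\M$. For a bounded complex $A'$ of flat $R'$-modules, let $\mathbf C(A')\in D(R')$ be the cone of \eqref{eq: ff} for the pair $(a_*\OO_T,a'_*A')$. It suffices to show that $\mathbf C(A')=0$ for every flat module $A'$.

We use the following structure theorem \cite[\S5.3 and \S8.5]{EJ}. Every flat $R'$-module has a finite right resolution by products $\prod_{\mathfrak p}A_{\mathfrak p}$, where $\mathfrak p$ runs over the primes and $A_{\mathfrak p}$ is the $\mathfrak p$-adic completion of a free $R'_{\mathfrak p}$-module.

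\emph{Step 1.} We claim that $\mathbf C$ commutes with products of flat modules, and that $\mathbf C(A_{\mathfrak p})$ is derived $\mathfrak p$-complete. Both properties hold for the source of \eqref{eq: ff} by adjunction. The sheaf $\Phi(a_*\OO_T)$ is, on each $V_j$, the union of its coherent subsheaves $M$. So the target is a homotopy limit of complexes $\RHom_{V_j}(M,\Phi a'_*A')$. For flat $A'$, these have cohomology
\[
\on{Ext}^i_{T'\times_BV_j}(M_{T'},P_{T'})\otimes_{R'}A'.
\]
The Ext modules are finitely generated by Lemma \ref{lemma: strata}(1). Both properties follow for these complexes, and they are preserved by limits.

\emph{Step 2.} Let $\mathsf K$ be the Koszul complex on generators of $\mathfrak p$. By Step 1 and the derived Nakayama lemma, it remains to show that $a'_*(\mathsf K\otimes A_{\mathfrak p})$ is good.

Choose an algebraically closed extension $\Omega$ of the residue field $\kappa(\mathfrak p)$, of degree at least $\dim_{\kappa(\mathfrak p)}A_{\mathfrak p}/\mathfrak pA_{\mathfrak p}$. Let $O$ be the local ring of $T'_\Omega$ at the corresponding closed point. It is flat over $R'_{\mathfrak p}$, with regular closed fiber. Lift a regular system of parameters of this fiber to a sequence $\mathbf u$. Then $\mathbf u$ is a regular sequence, and $O/(\mathbf u)$ is flat over $R'_{\mathfrak p}$ with closed fiber $\Omega$.

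The complex $\mathsf K\otimes O/(\mathbf u)$ is perfect on $T'_\Omega$ and supported at a closed point. By Proposition \ref{prop: all points} over $\Omega$, and adjunction for $\M_\Omega\to\M$, its direct image on $\M$ is good. A map of flat $R'_{\mathfrak p}$-modules that is an isomorphism modulo $\mathfrak p$ becomes a quasi-isomorphism after tensoring with $\mathsf K$. Comparing both modules with free modules, we see that $\mathsf K\otimes A_{\mathfrak p}$ is a summand of $\mathsf K\otimes O/(\mathbf u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Theorem \ref{thm: Higgs} remains true over an \'etale neighborhood $B'$. Indeed, morphisms over $B'$ are the summand of the morphisms between direct images cut out by the diagonal idempotent of $\OO(B'\times_BB')$. By Proposition \ref{prop: comparison}, $\Phi_\cP$ is therefore fully faithful over the members of an \'etale cover of $B^{(1)}$.

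Let $A'$ be a flat module on a smooth affine chart of $\Loc$. It is resolved by its \v{C}ech complex for this cover, and $\Phi_\cP$ takes this resolution to the \v{C}ech resolution of its image. By adjunction, the map \eqref{eq: ff} for $\Phi_\cP$ is an isomorphism for each term and each $A\in\Dfl(\Loc)$. So it is an isomorphism for $A'$. This proves full faithfulness.

Every smooth affine chart of $\Loc$ has a smooth affine cover by fiber products with open subsets of the schemes $\on{Op}_{\ell,m}$, by Proposition \ref{prop: opers}. Lemma \ref{lemma: descent}, applied to this cover, shows that flat modules on affine open subsets of the $\on{Op}_{\ell,m}$ generate $\Dfl(\Loc)$. By \eqref{eq: P and V}, their images generate $D^{\mathrm{BD}}(\Bun)$. The compatibility with the Hecke functor is Theorem \ref{thm: kernel}.
\end{proof}

\begin{remark}\label{remark: constant}
The constant $\cD$-module $\OO$ is right orthogonal to $D^{\mathrm{BD}}(\Bun)$. To see this, let $a:T\to\Loc$ be a smooth affine chart and put $\mathbf H=\RHom(\Phi_\cP a_*\OO_T,\OO)$. This complex is bounded below. Using Proposition \ref{prop: comparison} at $b=0$, adjunction gives
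\[
\mathbf H\otimes\E_x\cong\RHom(\Phi_\cP a_*\OO_T,\sH_x\OO).
\]
The complex $\sH_x\OO$ has a cohomology sheaf $\OO$ in each of the degrees $1-n,3-n,\dots,n-1$. Comparing the lowest degrees on the two sides gives $\mathbf H=0$.
\end{remark}

\end{document}
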